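\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{intromain}{Theorem~\ref{sta:main}}
\newtheorem*{introexotic}{Corollary~\ref{sta:K3}}
\newtheorem*{introlocal}{Theorem~\ref{sta:Tn}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cns}[equation]{Construction}
\newtheorem{notn}[equation]{Convention}
\newtheorem{exa}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sph}{\mathbb{S}}
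\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Real}{Real}
\DeclareMathOperator{\Be}{Be}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hm}{H}

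\title{An Ostrowski Theorem for Six-Functor Formalisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify the realizations of Morel--Voevodsky's stable $\Aff^1$-homotopy theory in spectra, and with them the minimal spectrum-valued six-functor formalisms.
Over a subfield of $\CC$, each is a real Betti realization or an adelic twist of the complex one; in positive characteristic there are none.
Uncountably many of the twists violate the Hodge index theorem.
\end{abstract}

\section{Introduction}

\paragraph{Realizations}
Let $k$ be a field and $\sigma:k\to\CC$ an embedding.
The assignment $X\mapsto\Sigma^\infty_+X(\CC)$ on smooth $k$-schemes extends to a colimit-preserving symmetric monoidal functor
\[
\Be_\sigma:\SH(k)\to\Sp,
\]
the complex Betti realization.
Taking real points instead, one obtains such a functor from each embedding $k\to\R$, and more generally from each ordering of~$k$.
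Behind these functors stand six-functor formalisms whose value on the point is the $\infty$-category of spectra, namely sheaves of spectra on $X(\CC)$ and on $X(\R)$.

Drew and Gallauer~\cite[Theorem~7.14]{DG} showed that this is the general pattern.
The system $X\mapsto\SH(X)$ is the initial cocomplete coefficient system, so every such system $C$ comes with exactly one realization $\SH\to C$.
This determines the common source of all realizations and leaves open what the targets are.
How many six-functor formalisms are there with a given value on the point?
In particular, is there a way of attaching stable homotopy types to algebraic varieties which has nothing to do with $\R$ or~$\CC$?

The philosophy of motives predicts that cohomology theories are scarce, and that any two Weil cohomologies become isomorphic after extending scalars.
With coefficients in a field of characteristic zero this is out of reach: it would imply that homological equivalence does not depend on the cohomology theory.
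We show that with coefficients in the sphere spectrum the question has a complete and unconditional answer.

\paragraph{Classification}
We first recall some earlier work.
Serre~\cite{Serre} found that the homotopy type of $X(\CC)$ may depend on~$\sigma$.
Its profinite completion is algebraic, and Sullivan~\cite{Sullivan} taught us to reassemble homotopy types from their profinite and rational parts.
Mixed Weil cohomologies and their comparisons have been studied by Cisinski--D\'eglise~\cite{CD} and Ayoub~\cite{AyoubWeil}, and Scholze~\cite{Scholze} and Aoki~\cite{Aoki} construct realizations from ring stacks.
Thomason~\cite{Thomason} proved that inverting a Bott element forces \'etale descent on algebraic $K$-theory.
Clausen--Mathew--Naumann--Noel~\cite{CMNN} obtained descent from chromatic localization, and Bachmann--Elmanto--{\O}stv{\ae}r~\cite{BEO} extended Thomason's theorem to all motivic spectra.

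Let $\Real(k)$ be the space of all colimit-preserving symmetric monoidal functors $\SH(k)\to\Sp$.
We impose no descent, connectivity or normalization condition.
This space embeds fully faithfully into the $\infty$-category of coefficient systems, and it records the cohomology of every presentable coefficient system with value $\Sp$ on the point (Proposition~\ref{sta:minimal}).
Write $\Sper(k)$ for the set of orderings of $k$, and $\Af$ for the finite adeles of~$\Q$.

\begin{intromain}
Let $k$ be a field with algebraic closure $\bar k$.
\begin{enumerate}[(a)]
\item If $k$ has positive characteristic then $\Real(k)$ is empty.
\item If $k$ has characteristic zero then $\Real(\bar k)$ is a set, and
\[
\Real(k)\simeq\Sper(k)\ \amalg\ \Real(\bar k)/\!\!/\Gal(\bar k/k).
\]
An element of $\Real(\bar k)$ is the same as a realization of $\SH(\bar k)$ in $\mathrm D(\Q)$ together with an equivalence over $\Af$ with the \'etale realization.
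\item If $\bar k\subseteq\CC$ has motivic Galois group $G$ then
\[
\Real(\bar k)\simeq\coprod_{P}\Aut(P)\backslash P(\Af),
\]
where $P$ runs through the isomorphism classes of $G$-torsors over $\Q$.
The trivial torsor contributes $G(\Q)\backslash G(\Af)$, and the identity coset is the Betti realization.
\end{enumerate}
\end{intromain}

Thus the real and the complex place are forced on us by the axioms, much as in Ostrowski's theorem.
The real realizations are rigid, but the complex one has twists.
These agree with the Betti realization at every prime, so they have the usual Betti numbers and satisfy the Lefschetz theorems.
Nevertheless many of them are not Galois conjugates of it, and a classical invariant tells them apart.

\begin{introexotic}
There are continuum many pairwise inequivalent realizations $\SH(\Q)\to\Sp$ with the same profinite completion as the complex Betti realization.
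There is a quartic K3 surface over $\Q$ whose signature in these realizations takes each of the values $-16,-8,0,8,16$.
\end{introexotic}

So neither the Hodge index theorem nor Hirzebruch's signature theorem follows from the six operations, even over the sphere spectrum.

Along the way we obtain a counterpart of Drew and Gallauer's theorem for \'etale sheaves.
Let $T(n)$ be the telescope of a $v_n$-self map at a prime~$p$.
Note that \'etale descent is not among the hypotheses.

\begin{introlocal}
Let $k$ be algebraically closed of characteristic zero and $n\geq1$.
\'Etale hypersheaves of $T(n)$-local spectra form the initial $T(n)$-local coefficient system over $k$.
\end{introlocal}

Our results have limits.
The parametrization in~(c) is only as explicit as the motivic Galois group.
We do not classify realizations in $\mathrm D(\Z)$ or $\mathrm D(\Q)$, and Example~\ref{exa:weight} shows that the key step fails for Eilenberg--Mac\,Lane coefficients.
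Nor do we decide which twists lift to unstable homotopy types.

\paragraph{Outline}
Everything rests on one remark: a realization $F$ is a retraction of the unit $\Sp\to\SH(k)$, and it takes dualizable objects to finite spectra.
Several parts of motivic homotopy theory are too close to ordinary homological algebra to be compatible with this, so $F$ must annihilate them.

In Section~\ref{sec:realizations} we relate realizations to coefficient systems, and reduce the case of a general base to that of a field.
In characteristic $p$, the Artin--Schreier cover yields an $\mathbb E_\infty$-ring with $p=0$ whose homology is too small for such a ring to exist (Section~\ref{sec:charp}).
In characteristic zero, Minkowski's theorem and Morel's computation of $\pi_{0,0}$ show that $F$ extends to $\bar k$ or inverts one of the maps $\rho$ and~$\eta$; inverting $\eta$ would kill the topological Hopf map (Section~\ref{sec:dichotomy}).
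Over $\bar k$, the failure of \'etale descent at $p$ is measured by a single finite motivic spectrum.
Its endomorphism ring is bounded above, hence cannot act on a nonzero finite spectrum, and so $F$ is $p$-adically \'etale (Section~\ref{sec:rigidity}).
The arithmetic square then leaves only rational data, which are governed by the motivic Galois group (Section~\ref{sec:gluing}).
In Section~\ref{sec:classification} we assemble the main theorem and use torsors under spin groups to change signatures.

The deep inputs are the theorems of Morel~\cite{Morel} and R\"ondigs~\cite{Roendigs} on low motivic stems, Bachmann's descriptions of the real \'etale and \'etale localizations~\cite{BachmannReal,BachmannEt}, the Bott inversion theorem of~\cite{BEO}, the computation of the cofiber of $\tau$~\cite{GWX,Pstragowski}, and Ayoub's connectivity theorem~\cite{AyoubHopf}.
Each is stated where it is used.

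\paragraph{Notation and conventions}
A \emph{tensor category} is a stable presentably symmetric monoidal $\infty$-category, and a \emph{tensor functor} is a colimit-preserving symmetric monoidal functor.
The initial tensor category is $\Sp$, with unit~$\Sph$.
Commutative ring spectra are $\mathbb E_\infty$-rings, and ordinary rings are identified with their Eilenberg--Mac\,Lane spectra.
Coefficient systems are those of~\cite[Definition~7.5]{DG}, and are always assumed to take values in tensor categories and tensor functors.
We write $\chi(M)\in\pi_0\End(\one)$ for the Euler characteristic of a dualizable object, and $S/\!\!/\Gamma$ for the quotient groupoid of a set by an abstract group.

We use three standard facts about $\SH$ without further comment.
It takes cofiltered limits of quasi-compact quasi-separated schemes along affine maps to colimits of tensor categories~\cite[Appendix~C]{Hoyois}.
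For $g:Y\to X$ finite \'etale one has $g_\sharp\simeq g_*$, the algebra $g_*\one$ is dualizable, and $\SH(Y)\simeq\Mod_{g_*\one}(\SH(X))$.
Finally, over a field of characteristic zero the compact objects are the dualizable ones, and they generate~\cite{Riou}.

\section{Realizations}
\label{sec:realizations}
This section sets up the objects to be classified.
We fix a noetherian scheme $B$ of finite dimension.

\subsection{Minimal coefficient systems}

\begin{defn}
For a commutative ring spectrum $R$, we let $\Real(B;R)$ be the space of tensor functors $\SH(B)\to\Mod_R$.
A \emph{realization} is a point of $\Real(B):=\Real(B;\Sph)$.
It is \emph{finite} if it takes compact objects to finite spectra.
\end{defn}

By~\cite[Theorem~7.14]{DG}, a coefficient system $C$ over $B$ with $C(B)\simeq\Sp$ determines a realization~$F_C$.
It sends a smooth $B$-scheme $f:X\to B$ to its homology $f_\sharp\one\in C(B)$.
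One can also go back.

\begin{cns}
\label{cns:CF}
Given a tensor functor $F:\SH(B)\to\cA$, put
\[
C_F(X):=\SH(X)\otimes_{\SH(B)}\cA .
\]
This is a coefficient system, and $\SH\to C_F$ is a morphism of such.
Indeed, on $\SH$ the pullbacks, the functors $f_\sharp$ for smooth $f$, and the functors $i_*$ for closed immersions $i$ are $\SH(B)$-linear and preserve colimits.
The localization axiom amounts to the full faithfulness of $i_*$ and the cofiber sequence $j_\sharp j^*\to\mathrm{id}\to i_*i^*$, with $j$ the open complement.
Base change, the projection formula, homotopy invariance and stability say that certain linear functors or transformations are invertible.
All of this is preserved by $-\otimes_{\SH(B)}\cA$.
Pushforwards and internal homs exist by presentability.
\end{cns}

\begin{prop}
\label{sta:minimal}
Let $F$ be a realization and $C$ a coefficient system with $C(B)\simeq\Sp$.
The space of morphisms $C_F\to C$ is the space of equivalences $F\simeq F_C$.
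In particular, $F\mapsto C_F$ embeds $\Real(B)$ fully faithfully into the $\infty$-category of coefficient systems.
\end{prop}
\begin{proof}
Among functors from $B$-schemes to tensor categories, $C_F$ is the pushout of $\SH$ along the map of constant functors $F:\SH(B)\to\Sp$.
A transformation $C_F\to C$ commutes with the functors $f_\sharp$ if and only if its restriction to $\SH$ does, because the image of $\SH(X)$ generates $C_F(X)$.
The spaces of morphisms $\SH\to C$ and of tensor functors $\Sp\to C(B)$ are contractible.
What remains is an identification of the two resulting functors $\SH(B)\to C(B)$.
\end{proof}

In this sense the $C_F$ are the minimal six-functor formalisms with values in spectra.

\subsection{Reduction to fields}

\begin{prop}
\label{sta:to-fields}
A finite realization of $\SH(B)$ factors through $\SH(k(b))$ for exactly one point $b\in B$, and the factorization is essentially unique.
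\end{prop}
\begin{proof}
For a closed subset $i:Z\to B$, the finite spectrum $E_Z=F(i_*\one)$ is an idempotent algebra.
Its homology with coefficients in any prime field is therefore zero or one-dimensional, spanned by the unit.
As the Euler characteristic does not depend on the field, $E_Z$ is $0$ or~$\Sph$.

Consider the closed subsets with $E_Z=\Sph$.
This family contains $B$ but not $\emptyset$, and it is closed under intersections because $E_{Z\cap Z'}=E_Z\otimes E_{Z'}$.
If it contains $Z\cup Z'$ then it contains $Z$ or $Z'$, because the fiber of $\Sph\to E_{Z\cup Z'}$ is the tensor product of the fibers for $Z$ and for~$Z'$.
Hence it has a least element, which is irreducible.
Let $b$ be its generic point.
By localization, $F$ factors uniquely through $\SH(U)$ for each nonempty open $U\subseteq\overline{\{b\}}$, and so through their colimit $\SH(k(b))$.
Any point with this property is recovered from the family just considered.
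\end{proof}

From now on the base is a field $k$.
We will not need to assume finiteness.

\section{Positive characteristic}
\label{sec:charp}
Here we show that fields of positive characteristic have no realizations.
Measuring the failure of descent along a finite cover by a commutative ring spectrum, and then using the Euler characteristic to constrain that ring, is an idea we take from~\cite{CMNN}.

\begin{rmk}
\label{rmk:HM}
A commutative ring spectrum $R$ with $p=0$ in $\pi_0R$ admits an $\F_p$-module structure.
This is due to Steinberger, and follows from the Hopkins--Mahowald theorem; see~\cite[\S\,4]{MNN}.
If $R\neq0$ then a shift of $\F_p$ splits off $R$, so $\Hm_*(R;\F_p)$ contains a shifted copy of the dual Steenrod algebra.
In particular $\dim\Hm_n(R;\F_p)\geq2$ for arbitrarily large~$n$.
\end{rmk}

\begin{prop}
\label{sta:charp}
If $k$ has characteristic $p>0$ then $\Real(k)$ is empty.
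\end{prop}
\begin{proof}
Let $g:\Aff^1\to\Aff^1$ be the Artin--Schreier map $x\mapsto x^p-x$, a torsor under $\Gamma=\Z/p$.
The realization of its \v Cech nerve in $\SH(\Aff^1)$ is $(g_\sharp\one)_{h\Gamma}$.
Define $E$ by the cofiber sequence
\[
(g_\sharp\one)_{h\Gamma}\to\one\to E .
\]
Then $g^*E=0$, hence $E\otimes g_\sharp\one=0$.
It follows that $\one\to E$ is an idempotent algebra, in particular a commutative one, and that $\chi(g_\sharp\one)$ maps to zero in~$E$.
By homotopy invariance this Euler characteristic may be computed at $0\in\Aff^1$, where the torsor is trivial.
So it equals $p$, and $p=0$ in~$E$.

Let $f:\Aff^1\to\Spec(k)$ be the structure map.
The functor $f_*$ is lax symmetric monoidal, and it preserves colimits because $f^*$ preserves compact objects.
We have $f_*\one\simeq\one$ and $f_*g_\sharp\one\simeq f_*g_*\one\simeq\one$.
If $F$ were a realization, then $R=F(f_*E)$ would be a commutative ring spectrum with $p=0$ sitting in a cofiber sequence
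\[
\Sph_{h\Gamma}\to\Sph\to R,
\]
for some action of $\Gamma$ on $\Sph$.
The induced action on the $\F_p$-module $\F_p$ is trivial, since its automorphism space is the discrete group $\F_p^\times$.
Thus $\Hm_n(R;\F_p)\cong\Hm_{n-1}(\Gamma;\F_p)$ is one-dimensional for every $n\geq2$.
This contradicts Remark~\ref{rmk:HM}.
\end{proof}

\section{Real and complex realizations}
\label{sec:dichotomy}
In this section $k$ has characteristic zero, and $\bar k$ is an algebraic closure.
We divide the realizations into two classes.
We show that the first consists of those which extend to $\bar k$ (Section~\ref{sec:complex}), and that the second consists of those attached to orderings (Section~\ref{sec:real}).

\begin{notn}
For a realization $F$ and a finite extension $g:\Spec(L)\to\Spec(k)$, we set $A_L:=F(g_*\one)$.
This is a commutative ring spectrum whose underlying spectrum is finite.
The space of extensions of $F$ to $\SH(L)$ is $\Map_{\CAlg}(A_L,\Sph)$.
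\end{notn}

\begin{defn}
A realization is \emph{complex} if $A_{k(\sqrt{-1})}\neq0$, and \emph{real} otherwise.
\end{defn}

\begin{rmk}
\label{rmk:GW}
Morel~\cite{Morel} identifies $\pi_0\End(\one)$ in $\SH(k)$ with the Grothendieck--Witt ring $\GW(k)$.
Under this identification $\langle-1\rangle=1+\eta\rho$, where $\eta:\Gm\to\one$ is the motivic Hopf map and $\rho:\one\to\Gm$ is the point $-1$.
A realization $F$ induces a ring map $\GW(k)\to\Z$, which sends each generator $\langle a\rangle$ to $\pm1$.
In view of the relation $\langle a\rangle+\langle-a\rangle=1+\langle-1\rangle$, this map is the rank if and only if $F\langle-1\rangle=1$.

The element $\chi(g_*\one)\in\GW(k)$ has rank $[L:k]$, as one sees over $\bar k$.
Consequently, if $F\langle-1\rangle=1$ then $A_L$ has Euler characteristic $[L:k]$, and in particular is nonzero.
\end{rmk}

\subsection{Complex realizations}
\label{sec:complex}

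\begin{lem}
\label{sta:Minkowski}
Let $L/k$ be finite Galois with group $\Gamma$, and suppose $A_L\neq0$.
Then the space of extensions of $F$ to $\SH(L)$ is a discrete $\Gamma$-torsor.
\end{lem}
\begin{proof}
The action of $\Gamma$ induces an equivalence $A_L\otimes A_L\simeq\prod_\Gamma A_L$.
Over any prime field, the Poincar\'e polynomial $P$ of $A_L$ thus satisfies $P^2=|\Gamma|\cdot P$, so it is $0$ or the constant $|\Gamma|$.
The Euler characteristic is independent of the field and $A_L$ is a nonzero finite spectrum, so $P=|\Gamma|$ for all fields.
Hence the integral homology of $A_L$ is free and concentrated in degree zero, and $A_L$ is a sum of $|\Gamma|$ copies of~$\Sph$.

It follows that $\pi_0A_L$ is a $\Gamma$-Galois extension of the ring $\Z$, and that $A_L$ is \'etale over~$\Sph$.
By Minkowski's theorem the Galois extension is split.
Finally, $\Map_{\CAlg}(A_L,\Sph)\simeq\Hom(\pi_0A_L,\Z)$ by the rigidity of \'etale algebras~\cite[\S\,7.5]{HA}.
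\end{proof}

\begin{prop}
\label{sta:complex}
Restriction identifies the homotopy quotient of $\Real(\bar k)$ by $\Gal(\bar k/k)$ with the space of complex realizations of $\SH(k)$.
\end{prop}
\begin{proof}
A realization which extends to $\SH(\bar k)$ is complex.
Conversely let $F$ be complex.
By Lemma~\ref{sta:Minkowski} it extends to $k'=k(\sqrt{-1})$, where $\langle-1\rangle=1$.
By Remark~\ref{rmk:GW} and Lemma~\ref{sta:Minkowski} again, it extends further to every finite Galois extension of~$k'$.
Therefore $A_L\neq0$ for every finite Galois extension $L/k$.

Since $\SH(\bar k)$ is the colimit of these $\SH(L)$, the fiber of $\Real(\bar k)\to\Real(k)$ over $F$ is the limit of a cofiltered system of $\Gal(L/k)$-torsors.
These are finite and nonempty, so the limit is a $\Gal(\bar k/k)$-torsor.
\end{proof}

\subsection{Real realizations}
\label{sec:real}

\begin{rmk}
\label{rmk:periodic}
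We will use the following descriptions of the two periodic localizations of $\SH(k)$.
\begin{enumerate}[(1)]
\item The tensor category $\SH(k)[\rho^{-1}]$ is equivalent to that of sheaves of spectra on the profinite space $\Sper(k)$, and the stalk at an embedding $k\to\R$ is the real Betti realization~\cite[Theorem~35, Proposition~36]{BachmannReal}.
\item The first homotopy group of the $\eta$-inverted sphere spectrum vanishes~\cite{Roendigs}.
In particular, the topological Hopf map $\Sph^1\to\Sph$ becomes zero in $\SH(k)[\eta^{-1}]$.
\end{enumerate}
\end{rmk}

\begin{prop}
\label{sta:real}
The space of real realizations is the set $\Sper(k)$.
\end{prop}
\begin{proof}
Let $F$ be real.
By Remark~\ref{rmk:GW} we have $F\langle-1\rangle=-1$, that is, $F(\eta)F(\rho)=-2$.
The invertible spectrum $F(\Gm)$ is a sphere.
A map of nonzero degree factors through it, so it is the $0$-sphere, and one of the integers $F(\eta)$, $F(\rho)$ is a unit.

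If $F(\eta)$ were a unit then $F$ would factor through $\SH(k)[\eta^{-1}]$.
The composite $\Sp\to\SH(k)\to\Sp$ would then kill the Hopf map, by Remark~\ref{rmk:periodic}(2).
But this composite is the identity.
So $F(\rho)$ is a unit, and $F$ factors uniquely through sheaves of spectra on $\Sper(k)$.

That tensor category is the colimit of the $\prod_T\Sp$, for $T$ ranging over the finite discrete quotients of $\Sper(k)$.
Tensor functors $\prod_T\Sp\to\Sp$ form the set $T$.
Thus the tensor functors from $\SH(k)[\rho^{-1}]$ to $\Sp$ form the set $\Sper(k)$.
All of them are real: otherwise one would extend to $\SH(k(\sqrt{-1}))[\rho^{-1}]$, which is zero because $k(\sqrt{-1})$ has no orderings.
\end{proof}

\section{Rigidity}
\label{sec:rigidity}
We next prove that over an algebraically closed field there is only one realization at each prime.

\begin{notn}
In this section and the next, $k$ is algebraically closed of characteristic zero.
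We fix a prime $p$, and write $\cA^\wedge_p$ for the $p$-completion of a tensor category and $\Sh(X_\et)$ for hypersheaves of spectra on the small \'etale site of~$X$.
\end{notn}

\subsection{The Bott element}

\begin{rmk}
\label{rmk:Bott}
We need three facts.
\begin{enumerate}[(1)]
\item There is an element $\tau\in\pi_{0,-1}(\one^\wedge_p)$ such that, for every $X$ of finite type over $k$, \'etale localization induces an equivalence $\SH(X)^\wedge_p[\tau^{-1}]\simeq\SH_\et(X)^\wedge_p$~\cite[Theorem~1.4(1)]{BEO}.
Here $\tau$ is inverted within $p$-complete objects.
\item For such $X$, the natural tensor functor $\Sh(X_\et)^\wedge_p\to\SH_\et(X)^\wedge_p$ is an equivalence~\cite[Theorem~6.6]{BachmannEt}.
\item The group $\pi_{0,-1}(\one^\wedge_p)$ is free of rank one over $\Z_p$, and for a generator $\tau$ one has
\[
\pi_{s,w}(\one^\wedge_p/\tau)\cong\operatorname{Ext}^{2w-s,\,2w}_{\mathrm{MU}_*\mathrm{MU}}(\mathrm{MU}_*,\mathrm{MU}_*)^\wedge_p ,
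\]
which vanishes for $s>2w$.
Over $\CC$ this is proved in~\cite{GWX,Pstragowski}.
It passes to $\bar\Q$ and from there to $k$, since extensions of algebraically closed fields are fully faithful on motivic spectra with finite coefficients~\cite{RO}.
\end{enumerate}
The element in~(1) is not divisible by $p$, being \'etale-locally invertible, so it is a generator as in~(3).
\end{rmk}

Let $Q\in\SH(k)$ be the cofiber of $\tau:\Sigma^{0,-1}\one/p\to\one/p$.
It is dualizable and annihilated by a power of~$p$.
A tensor functor from $\SH(X)$ to a $p$-complete tensor category inverts $\tau$ if and only if it kills the pullback of~$Q$.

\begin{lem}
\label{sta:acyclic}
Let $F:\SH(k)\to\cA$ be a tensor functor and $N\in\cA$.
The spectrum of maps from $N$ to $F(Q)$ is $K(n)$-acyclic and $T(n)$-acyclic for all $n\geq1$.
\end{lem}
\begin{proof}
This spectrum is a module over the ring spectrum $\End(Q)$, so it is enough to treat the latter.
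The object $Q$ has four cells, of weights $0$ and $-1$.
By Remark~\ref{rmk:Bott}(3), $\pi_{s,w}(Q)=0$ for $s>2w+1$.
Hence $\pi_s\End(Q)=0$ for large $s$.
A spectrum which is bounded above is a filtered colimit of finite extensions of Eilenberg--Mac\,Lane spectra, and these are acyclic for $K(n)$ and~$T(n)$.
\end{proof}

\subsection{Complete realizations}

\begin{thrm}
\label{sta:rigidity}
Let $R$ be a connective commutative ring spectrum such that $\Hm_m(R;\F_p)=0$ for large $m$.
The space of tensor functors $\SH(k)\to(\Mod_R)^\wedge_p$ is contractible.
Its unique point is the \'etale realization.
\end{thrm}
\begin{proof}
Let $F$ be such a functor and $M=F(Q)$.
The compact objects of $(\Mod_R)^\wedge_p$ form the thick subcategory generated by $R/p$.
Since $M$ is dualizable, $M/p^r$ is compact for all $r$, and for large $r$ it has $M$ as a retract.
Thus $M$ is compact.
In particular it is bounded below, and $\Hm_*(M;\F_p)$ is concentrated in finitely many degrees.

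For large $n$ the Atiyah--Hirzebruch spectral sequence therefore collapses, giving $K(n)_*M\cong\Hm_*(M;\F_p)[v_n^{\pm1}]$.
The left side vanishes by Lemma~\ref{sta:acyclic}.
By the Hurewicz theorem $M/p=0$, and so $M=0$.

We conclude that $F$ factors uniquely through $\SH(k)^\wedge_p[\tau^{-1}]$.
By Remark~\ref{rmk:Bott} this is $\Sp^\wedge_p$, the initial $p$-complete tensor category.
\end{proof}

The hypothesis holds for every flat $\Sph$-algebra.
So a cohomology theory with K\"unneth formula which lifts to the sphere is $p$-adically \'etale cohomology, in exactly one way.
The hypothesis cannot be dropped.

\begin{exa}
\label{exa:weight}
Take $R=\F_p$.
The weight complex functor from geometric motives over $k$ with $\F_p$-coefficients to complexes of Chow motives is symmetric monoidal~\cite{AokiWeight}.
\'Etale homology, regarded as a complex with zero differential, is a symmetric monoidal functor on Chow motives.
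Together they give a tensor functor $\SH(k)\to\mathrm D(\F_p)$.
It kills $\tau$, whose source and target have weight complexes concentrated in different degrees.
So it is not the \'etale realization.
\end{exa}

\subsection{\'Etale sheaves as an initial object}
Call a coefficient system \emph{$T(n)$-local} if all mapping spectra in all its values are $T(n)$-local.
Recall from~\cite[\S\,5]{CSY} that $\Sp_{T(n)}$ is an idempotent tensor category, whose modules are exactly the stable presentable $\infty$-categories with $T(n)$-local mapping spectra.

\begin{thrm}
\label{sta:Tn}
For $n\geq1$, the functor $X\mapsto\Sh(X_\et)\otimes\Sp_{T(n)}$ is the initial $T(n)$-local coefficient system over~$k$.
\end{thrm}
\begin{proof}
By Construction~\ref{cns:CF}, $\SH(-)\otimes\Sp_{T(n)}$ is a coefficient system.
Its morphisms to a $T(n)$-local system $C$ are the same as morphisms $\SH\to C$, so it is initial by~\cite[Theorem~7.14]{DG}.
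The image of $Q$ in $\SH(X)\otimes\Sp_{T(n)}$ has an endomorphism spectrum which is $T(n)$-local and, by Lemma~\ref{sta:acyclic}, $T(n)$-acyclic.
So this image is zero.
As $T(n)$-local categories are $p$-complete, Remark~\ref{rmk:Bott} shows that the natural functors
\[
\SH(X)\to\SH_\et(X)\leftarrow\Sh(X_\et)
\]
both become equivalences after tensoring with $\Sp_{T(n)}$.
\end{proof}

\section{Gluing}
\label{sec:gluing}
By Theorem~\ref{sta:rigidity}, a realization of $\SH(k)$ is determined at every prime.
We now identify the data which remain (Section~\ref{sec:square}) and describe them in terms of the motivic Galois group (Section~\ref{sec:Galois}).

\subsection{The arithmetic square}
\label{sec:square}
Let $\hat\Sph=\prod_p\Sph^\wedge_p$.
The positive stable stems are finite, so $\hat\Sph\otimes\Q=\Af$.
The following form of Sullivan's arithmetic square is well known; we include the short proof.

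\begin{lem}
\label{sta:square}
The functor $\Perf(\Sph)\to\Perf(\hat\Sph)\times_{\Perf(\Af)}\Perf(\Q)$ is an equivalence.
\end{lem}
\begin{proof}
It is fully faithful because $\Sph=\hat\Sph\times_{\Af}\Q$.
Let $(M,V,\theta)$ be an object of the target.
Choose a finite sum of spheres $N$ with $N\otimes\Q\simeq V$.
After multiplying this identification by a positive integer, $\theta$ is the rationalization of a map $N\otimes\hat\Sph\to M$.
The cofiber $T$ of this map is a perfect $\hat\Sph$-module which vanishes rationally, so it is annihilated by some $m>0$.
Then $T$ is a retract of $T/m$, which lies in the thick subcategory generated by $\hat\Sph/m=\Sph/m$.
Hence $T$ is a finite spectrum and $T\otimes\hat\Sph\simeq T$.
Thus $(M,V,\theta)$ is an extension of two objects in the image of an exact fully faithful functor, and lies in the image itself.
\end{proof}

\begin{prop}
\label{sta:gluing}
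The space $\Real(k;\hat\Sph)$ is contractible.
If $R_\et\in\Real(k;\Af)$ denotes the image of its unique point, then $\Real(k)$ is the fiber of $\Real(k;\Q)\to\Real(k;\Af)$ over $R_\et$.
\end{prop}
\begin{proof}
Compact objects of $\SH(k)$ are dualizable.
So for any $R$, the space $\Real(k;R)$ is that of exact symmetric monoidal functors $\SH(k)^\omega\to\Perf(R)$.
The second statement thus follows from the first and Lemma~\ref{sta:square}.

The functor $\Perf(\hat\Sph)\to\prod_p\Sp^\wedge_p$ is fully faithful, because it is so on the unit.
By Theorem~\ref{sta:rigidity} there is an essentially unique tensor functor $\SH(k)\to\prod_p\Sp^\wedge_p$.
We only have to see that it takes each compact object into $\Perf(\hat\Sph)$.
A given compact object is defined over a countable algebraically closed subfield $k_0$, which we may embed in~$\CC$.
By uniqueness, the restriction of our functor to $\SH(k_0)$ is the completed Betti realization, which has the required property.
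\end{proof}

\subsection{The motivic Galois group}
\label{sec:Galois}

\begin{notn}
Fix an embedding $k\subseteq\CC$.
Let $\Be_\Q:\SH(k)\to\mathrm D(\Q)$ be the rational Betti realization, with right adjoint $\Be_*$, and put $\cH=\Be_\Q\Be_*\Q$.
This is Ayoub's motivic Hopf algebra.
It is connective~\cite[Corollaire~2.105]{AyoubHopf}, and the \emph{motivic Galois group} is the affine group scheme $G=\Spec(\pi_0\cH)$ over~$\Q$.
It coincides with Nori's group~\cite{CG}.
Torsors are taken for the fpqc topology.
\end{notn}

The next argument is the usual classification of fiber functors by torsors~\cite[Theorem~3.2]{DM}.
Connectivity of $\cH$ is what allows us to do without an abelian category.

\begin{prop}
\label{sta:torsors}
The space $\Real(k)$ is the set of isomorphism classes of pairs $(P,x)$, where $P$ is a $G$-torsor over $\Q$ and $x\in P(\Af)$.
The rational cohomology of the realization attached to $(P,x)$ is the twist of Betti cohomology by~$P$.
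\end{prop}
\begin{proof}
The functor $\Be_*$ preserves colimits and is conservative.
It satisfies the projection formula because $\SH(k)$ is generated by dualizable objects.
Hence $\mathrm D(\Q)\simeq\Mod_{\Be_*\Q}(\SH(k))$, and
\[
\mathrm D(\Q)\otimes_{\SH(k)}\mathrm D(\Q)\simeq\Mod_{\cH}.
\]
For an ordinary $\Q$-algebra $\Lambda$, the space of automorphisms of $\Be_\Q\otimes\Lambda$ in $\Real(k;\Lambda)$ is therefore
\[
\Map_{\CAlg}(\cH,\Lambda)\simeq\Hom(\pi_0\cH,\Lambda)=G(\Lambda).
\]

By faithfully flat descent, $\Lambda\mapsto\Real(k;\Lambda)$ is an fpqc sheaf of spaces on ordinary $\Q$-algebras.
We have just shown that its subsheaf of sections locally equivalent to $\Be_\Q$ is the classifying stack $\mathrm BG$.
By the uniqueness in Proposition~\ref{sta:gluing} we have $R_\et\simeq\Be_\Q\otimes\Af$.
Since $\Q\to\Af$ is faithfully flat, every rational realization in the fiber over $R_\et$ lies in this subsheaf.
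So $\Real(k)$ is the fiber of $\mathrm BG(\Q)\to\mathrm BG(\Af)$ over the trivial torsor, which is the groupoid of pairs $(P,x)$.
An automorphism of $P$ fixing $x$ is the identity over $\Af$, and hence over~$\Q$.
The last statement describes the descent datum attached to~$P$.
\end{proof}

\section{Spectral six-functor formalisms}
\label{sec:classification}
In Section~\ref{sec:main} we put the preceding results together.
In Section~\ref{sec:signatures} we show that the adelic twists include realizations which are new.

\subsection{Main result}
\label{sec:main}

\begin{thrm}
\label{sta:main}
Let $k$ be a field with algebraic closure $\bar k$.
\begin{enumerate}[(a)]
\item If $k$ has positive characteristic then $\Real(k)$ is empty.
\item If $k$ has characteristic zero then $\Real(\bar k)$ is a set, and
\[
\Real(k)\simeq\Sper(k)\ \amalg\ \Real(\bar k)/\!\!/\Gal(\bar k/k).
\]
An element of $\Real(\bar k)$ is the same as a realization of $\SH(\bar k)$ in $\mathrm D(\Q)$ together with an equivalence over $\Af$ with the \'etale realization.
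\item If $\bar k\subseteq\CC$ has motivic Galois group $G$ then
\[
\Real(\bar k)\simeq\coprod_{P}\Aut(P)\backslash P(\Af),
\]
where $P$ runs through the isomorphism classes of $G$-torsors over $\Q$.
The trivial torsor contributes $G(\Q)\backslash G(\Af)$, and the identity coset is the Betti realization.
\end{enumerate}
\end{thrm}
\begin{proof}
Part~(a) is Proposition~\ref{sta:charp}, and part~(c) is Proposition~\ref{sta:torsors}.
In~(b), the space $\Real(\bar k)$ is the limit of the $\Real(k_0)$ over the countable algebraically closed subfields $k_0\subseteq\bar k$.
These are sets by~(c), hence so is the limit.
The rest is Propositions~\ref{sta:complex}, \ref{sta:real} and~\ref{sta:gluing}.
\end{proof}

\begin{cor}
Let $B$ be a noetherian scheme of finite dimension.
The space of finite realizations of $\SH(B)$ is $\coprod_b\Real(k(b))$, where $b$ ranges over the points of $B$ of characteristic zero.
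For $B=\Spec(\Z)$ it consists of the real Betti realization and the adelic twists of the complex one.
\end{cor}
\begin{proof}
Combine Proposition~\ref{sta:to-fields} with Theorem~\ref{sta:main}.
Over a field of characteristic zero every realization is finite, since compact objects are dualizable.
\end{proof}

\subsection{Signatures}
\label{sec:signatures}

\begin{notn}
Let $k\subseteq\CC$, and let $F$ be the restriction to $\SH(k)$ of a realization of $\SH(\bar k)$, where $\bar k\subseteq\CC$.
For smooth $X$ we write $\Hm^*_F(X)$ for the integral cohomology ring of the coalgebra $F(\Sigma^\infty_+X)$.
By Theorem~\ref{sta:rigidity} there are natural ring isomorphisms
\begin{equation}
\label{eq:genus}
\Hm^*_F(X)\otimes\Z_p\cong\Hm^*(X(\CC);\Z_p)
\end{equation}
for all $p$.
In particular $\Hm_F^2(\PP^3)$ has a generator $h$, unique up to sign.
If $X\subset\PP^3$ is a smooth surface, we orient $\Hm^4_F(X)\cong\Z$ by $h^2>0$.
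This makes $\Hm^2_F(X)$ a unimodular lattice, and we call $h^\perp$ its primitive part.
For every complex Betti realization, the signature of this lattice is the usual one, which depends only on the degree of~$X$.
\end{notn}

\begin{thrm}
\label{sta:exotic}
Let $k$ be $\CC$ or a subfield of $\bar\Q$.
For $d\geq4$, let $(a_d,b_d)$ be the signature of the primitive cohomology of a smooth complex surface of degree $d$ in $\PP^3$.
There are smooth surfaces $X_d\subset\PP^3_k$ of degree $d$ with the following property.
For every sequence of integers $(j_d)_{d\geq4}$ with $-a_d\leq4j_d\leq b_d$, there is a complex realization $F$ of $\SH(k)$ such that the primitive part of $\Hm^2_F(X_d)$ has signature
\[
(a_d+4j_d,\ b_d-4j_d)\qquad\text{for all }d\geq4 .
\]
\end{thrm}
\begin{proof}
Let $G$ be the motivic Galois group of $\bar k$.
For a smooth surface $X_d$ of degree $d$, it acts on $V_d=\Hm^2_{\mathrm{prim}}(X_d(\CC);\Q(1))$ through the orthogonal group.
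We first choose $X_d$ so that the image contains $\SO(V_d)$.
For $d\geq4$, the monodromy of the universal family is Zariski dense in $\mathrm O(V_d)$~\cite{Beauville}.
If $k=\CC$, take $X_d$ very general.
Its Mumford--Tate group contains a subgroup of finite index of the monodromy~\cite[Proposition~7.5]{Deligne}, and is contained in the image of~$G$.
If $k\subseteq\bar\Q$, Hilbert irreducibility provides $X_d$ over $\Q$ such that the image of $\Gal(\bar\Q/\Q)$ on $V_d\otimes\Q_\ell$ contains the monodromy~\cite{Terasoma}.
This Galois action factors through the $\Q_\ell$-points of the motivic Galois group of $\Q$.
That group is an extension of $\Gal(\bar\Q/\Q)$ by $G$~\cite[\S\,9.1]{HMS}, so the image of $G$ has finite index in its image, and contains $\SO(V_d)$.

Next we lift these orthogonal groups to $G$.
As an affine group scheme in characteristic zero, $G$ is the semidirect product of a prounipotent normal subgroup and a proreductive group $G_{\mathrm{red}}$.
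The former acts trivially on each $V_d$.
The simply connected cover of the derived group of $G_{\mathrm{red}}^\circ$ is a product of almost simple groups over $\Q$, and it maps onto each $\SO(V_d)$.
Since $\dim V_d\geq21$, the Lie algebra of $\SO(V_d)$ is simple.
So exactly one factor acts nontrivially on $V_d$, and this factor is $\Spin(V_d)$.
Different $d$ give different factors, as their dimensions differ.
We obtain a homomorphism
\[
H:=\prod_{d\geq4}\Spin(V_d)\longrightarrow G
\]
such that $H$ acts on $V_d$ in the standard way through its $d$-th factor.

Finally we construct an $H$-torsor.
The real quadratic form of signature $(a_d+4j_d,b_d-4j_d)$ has the same dimension, discriminant and Hasse invariant as $V_d\otimes\R$.
Its class in $\Hm^1(\R,\SO(V_d))$ therefore lifts to $\Hm^1(\R,\Spin(V_d))$.
For a connected linear group over $\Q$, every torsor over $\R$ comes from one over $\Q$~\cite[Proposition~6.17]{PR}.
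Let $P_d$ be a $\Spin(V_d)$-torsor over $\Q$ obtained in this way.
It has a $\Q_p$-point for every $p$ by Kneser's theorem~\cite[Theorem~6.4]{PR}.
A model of it has a $\Z_p$-point for almost all $p$, by Lang's theorem and Hensel's lemma.
So $P_d(\Af)\neq\emptyset$.

Let $P$ be the $G$-torsor induced from the $H$-torsor $\prod_dP_d$.
It has an $\Af$-point $x$, and we let $F$ be the restriction to $\SH(k)$ of the realization attached to $(P,x)$.
The group $H$ has no nontrivial characters, so it acts trivially on $\Q(1)$, on the class $h$, and on $\Hm^4$.
By Proposition~\ref{sta:torsors}, the primitive part of $\Hm^2_F(X_d)\otimes\Q$ is thus the twist of the quadratic space $V_d$ by $P_d$.
It has the required signature.
\end{proof}

\begin{cor}
\label{sta:K3}
There are continuum many pairwise inequivalent realizations $\SH(\Q)\to\Sp$ with the same profinite completion as the complex Betti realization.
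There is a quartic K3 surface over $\Q$ whose signature in these realizations takes each of the values $-16,-8,0,8,16$.
\end{cor}
\begin{proof}
All complex realizations of $\SH(\Q)$ have equivalent profinite completions, by Propositions~\ref{sta:complex} and~\ref{sta:gluing}.
Since $b_d\geq19$, we may choose each $j_d\in\{0,1\}$ freely in Theorem~\ref{sta:exotic}, and the sequence $(j_d)$ is an invariant of~$F$.
For $d=4$ we have $(a_4,b_4)=(2,19)$, so $j_4$ may be any of $0,\ldots,4$, and $\Hm^2_F(X_4)$ has signature $-16+8j_4$.
\end{proof}

\begin{rmk}
By~\eqref{eq:genus}, $\Hm^2_F(X_4)$ is always an even unimodular lattice of rank $22$.
There are exactly five of these, and we have realized them all.
Those of signature $\pm8$ are not the intersection form of any simply connected closed smooth $4$-manifold, by Rokhlin's theorem.
By Proposition~\ref{sta:minimal}, each of the five is nevertheless the middle cohomology of a K3 surface in a six-functor formalism with values in spectra.
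\end{rmk}

\end{document}
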